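\documentclass[aps,pra,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Fid}{\mathcal{F}}

\begin{document}

\title{Iterated virtual noiseless amplification: optimal noise tolerance and loss scaling \\ in continuous-variable quantum key distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Noiseless amplification can be emulated on heterodyne data by Gaussian post-selection, which improves continuous-variable quantum key distribution but discards most of the data. We introduce a virtual amplifier that has no failure outcome and acts on any bounded function of the data, and we iterate it. Using only coherent states, a heterodyne or phase-randomized homodyne receiver, and classical processing, we obtain a key that is composably secure against general attacks over every phase-insensitive Gaussian channel that is not entanglement breaking. On a line with transmittance $T$ and an excess noise of $2(1-\delta)$ shot-noise units, the rate is at least $T\exp[-C\ln^2(2/\delta)]$, where $C$ is an absolute constant. No repeaterless protocol has a higher noise threshold or a better scaling with $T$.
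\end{abstract}

\maketitle

Continuous-variable quantum key distribution (CV QKD) needs only modulated laser light and coherent detection \cite{Grosshans02,Weedbrook04}. Two limits apply to it, as to any protocol without repeaters. The key rate is at most of the order of the transmittance $T$ \cite{TGW,PLOB}, and it is zero once the input-referred excess noise $\xi$ reaches two shot-noise units, where the line becomes entanglement breaking \cite{Holevo08,Curty04}. The noise thresholds of the usual Gaussian protocols lie far below this value \cite{Pirandola20,Usenko25}.

Heralded noiseless amplification \cite{Ralph09} extends the secure range \cite{Blandino12}. Fiur\'a\v{s}ek and Cerf \cite{FC12}, and independently Walk \textit{et al.} \cite{Walk13}, showed that it can be replaced by a Gaussian post-selection of heterodyne data. This virtual amplifier has been demonstrated \cite{Chrzanowski14} and studied at finite block size \cite{Hosseinidehaj20}. It needs a cutoff, however, and its success probability falls steeply as the cutoff grows. It also leaves the noise threshold far from $\xi=2$.

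Mele, Lami and Giovannetti proved that key can be generated for every $\xi<2$ \cite{Mele25}, but by entanglement distillation, which requires quantum memories and non-Gaussian operations. With Gaussian measurements and classical processing, Navascu\'es \textit{et al.} reached the entanglement limit against individual attacks, but not against collective ones \cite{Navascues05}. For the standard qubit protocols, classical processing is now known to stop short of the entanglement limit \cite{Sun26,Mishra26,Shi26}.

In this paper, we show that classical processing of coherent-state data meets both limits at once: the rate is linear in $T$ for every $\xi<2$. Its lower bound decays only quasi-polynomially as $\xi$ approaches $2$. The result holds against general attacks, with no appeal to the optimality of Gaussian attacks. It also covers a single homodyne detector, to which the emulation of Ref.~\cite{FC12} does not apply.

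The following picture is only a guide to the proof. The eavesdropper (Eve) can learn about a measured amplitude only to the extent that the corresponding mode is excited. Entanglement makes the correlation between the amplitudes of the sender (Alice) and the receiver (Bob) slightly larger than their excitation. If each of them multiplies the amplitudes of two pulses, this small advantage doubles, but the signal becomes weaker. A virtual amplifier restores the signal while keeping most of the advantage, and the cycle is repeated. The loss of the line is compensated only once, before the first cycle, so it costs only one factor of $T$.

\medskip
\textit{CV QKD protocols}.---Let $\mathcal{L}$ be a phase-insensitive Gaussian channel with transmittance or gain $T>0$, which turns the vacuum into a thermal state with $\bar n$ photons. We set
\begin{equation}
\xi=2\bar n/T,\qquad \delta=1-\xi/2 .
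\end{equation}
The channel is entanglement breaking exactly when $\delta\le0$ \cite{Holevo08}.

Alice sends Gaussian-modulated coherent states with one photon on average. Equivalently \cite{Grosshans03}, she sends one mode of a two-mode squeezed vacuum and heterodynes the other, with outcome $\gamma$. After $\mathcal{L}$, her mode $\hat a$ and Bob's mode $\hat b$ are in a Gaussian state with
\begin{equation}
\langle\hat a^\dagger\hat a\rangle=1,\qquad \langle\hat b^\dagger\hat b\rangle=\mu=T(2-\delta),\qquad \langle\hat a\hat b\rangle=\sqrt{2T}.
\label{moments}
\end{equation}
Bob uses one of two receivers. Either he heterodynes, with outcome $\beta$, or he measures $\hat x_\theta=(\hat be^{-i\theta}+\hat b^\dagger e^{i\theta})/\sqrt2$ for a privately chosen uniform phase $\theta$, with outcome $x$. Everything else is classical, and uses an authenticated two-way public channel.

\medskip\noindent
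\textbf{Theorem.} \emph{There is an absolute constant $C$ such that, for either receiver and every $\mathcal{L}$ with $\delta>0$, there is a classical post-processing with the following properties. It is composably secure against arbitrary attacks, with errors exponentially small in the number of pulses. Its abort probability on $\mathcal{L}$ tends to zero. Its asymptotic key rate, in bits per pulse, satisfies}
\begin{equation}
K\ \ge\ \min(T,1)\,\exp\!\big[-C\ln^2(2/\delta)\big].
\label{main}
\end{equation}

For $\delta\le0$ no protocol yields a key \cite{Curty04}, and for $T<1$ every protocol has $K\le-\log_2(1-T)$ \cite{PLOB}. Hence the best rate with this hardware is $\Theta(T)$ as $T\to0$ for each fixed $\xi<2$, and zero otherwise.

We first design the processing for the case where the channel is $\mathcal{L}$ and Eve holds the purification. Arbitrary attacks are treated at the end.

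\medskip
\textit{Virtual links}.---We describe processed data as if they came from measuring an effective quantum system. A \emph{link} consists of vectors $|\Psi_p\rangle$ on Alice's, Bob's and Eve's spaces, labeled by a public record $p$ from a finite set, with $\sum_p\|\Psi_p\|^2=1$. For each $p$, it also specifies local measurements $\Pi_A$ and $\Pi_B$ with complex outcomes $\phi$ and $\psi$. Their first moments are
\begin{equation}
F=\int\phi\,d\Pi_A,\qquad G=\int\psi\,d\Pi_B .
\end{equation}
These operators may depend on $p$, and averages $\langle\cdot\rangle$ include the sum over $p$.

A link \emph{costs $m$ pulses} if a classical protocol on the data of $m$ pulses produces the same joint state of $\phi$, $\psi$, the transcript $p$ and Eve's system. Only this joint state has to be reproduced, so the quantum systems of Alice and Bob may be fictitious.

We speak of a \emph{$(u,v,d)$ link} if $|\phi|\le1$, $|\psi|\le1$, and
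\begin{equation}
\langle F^\dagger F\rangle\le u,\qquad \langle G^\dagger G\rangle\le v,\qquad |\langle FG\rangle|^2\ge e^{d}\,uv .
\label{link}
\end{equation}
For $d>0$ this violates the Hillery--Zubairy separability condition \cite{HZ06,HDN09}. We call $d$ the \emph{gap}.

Two operations are immediate. First, multiplying the outcomes by constants of modulus at most one lowers any of $u$, $v$, $d$ at will, and can make $\langle FG\rangle=e^{d/2}\sqrt{uv}$ exactly. We use this without comment. Second, if each party multiplies the outcomes of $k$ independent copies, the first moments become $F^{\otimes k}$ and $G^{\otimes k}$. This gives a
\begin{equation}
(u^k,v^k,kd)\ \text{link}.
\label{product}
\end{equation}

Unbounded outcomes are handled by clipping (Appendix A).

\medskip\noindent
\textbf{Lemma 1.} \emph{Suppose that a link satisfies (\ref{link}) with $d\ge0$, $|\psi|\le1$ and $\E|\phi|^4\le4^4$. For any $0<\epsilon\le1/100$, Alice can turn it into an $(\epsilon^3u^2,\,v,\,d-5\epsilon)$ link.}

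\medskip
\textit{Virtual noiseless amplification}.---Take $M$ copies of a link, with outcomes $\phi_j$ and $\psi_j$, and fix a small $\kappa>0$. Bob draws a secret uniform phase $\Phi$. For each $j$ he announces a symbol $w_j\in\{\pm1,\pm i\}$, drawn with probability
\begin{equation}
\Pr(w_j|\psi_j,\Phi)=\tfrac14\big[1+2\kappa\,\mathrm{Re}(\bar w_je^{-i\Phi}\psi_j)\big].
\label{announce}
\end{equation}
The new outcomes are
\begin{equation}
\phi'=\frac{1}{\sqrt M}\sum_{j=1}^M w_j\phi_j,\qquad \psi'=e^{i\Phi}.
\label{newout}
\end{equation}
Hiding a random symbol in a block of weakly correlated data is familiar from reconciliation at low signal-to-noise ratio \cite{Leverrier08,Leverrier09}. Here it has a quantum interpretation. We show in Appendix B that Bob's procedure is equivalent to gathering the excitations of his $M$ systems into one fictitious oscillator and measuring its phase. The correlation $\langle FG\rangle$ is multiplied by $g=\kappa\sqrt M$, and the bound on $\langle G^\dagger G\rangle$ by essentially $g^2$. These are the effects of a noiseless amplifier of gain $g$ on a weak field, but no outcome is rejected.

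\medskip\noindent
\textbf{Lemma 2.} \emph{Let $0<\epsilon\le1/100$, $15\epsilon\le d\le2$ and $u,v\le1$. From $\lceil1/v\rceil$ copies of a $(u,v,d)$ link, Bob's amplification followed by Alice's clipping gives an $(\epsilon^3u^2,\,\epsilon,\,d-15\epsilon)$ link. The same holds with the parties exchanged.}

\medskip
\textit{Iterated amplification}.---Call a link \emph{standard with gap $d$} if it is an $(\epsilon^2,\epsilon^6,d)$ link with $\epsilon=d/100$. Let $d<1$. We multiply two standard links, let Bob amplify, and then let Alice amplify:
\begin{equation}
(\epsilon^2,\epsilon^6,d)\to(\epsilon^4,\epsilon^{12},2d)\to(\epsilon^{11},\epsilon,2d-15\epsilon)\to(\epsilon,\epsilon^5,2d-30\epsilon).
\label{cycle}
\end{equation}
The three arrows consume at most $2$, $2\epsilon^{-12}$ and $2\epsilon^{-11}$ copies per output. The final gap is $1.7d$, and we have $\epsilon\ge(3\epsilon/2)^2$ and $\epsilon^5\ge(3\epsilon/2)^6$. One cycle therefore turns at most $8\epsilon^{-23}$ standard links with gap $d$ into one standard link with gap $3d/2$.

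It remains to start the iteration. By adding Gaussian noise to his outcomes, Bob can emulate extra loss, which lowers $T$ and leaves $\delta$ unchanged. He lowers it to $T'=\min(T,\delta/200)$. He then keeps only the phase of each outcome, $\psi=\beta/|\beta|$ or $\psi=e^{i\theta}\,\mathrm{sgn}\,x$, while Alice clips $\gamma$. Appendix C proves the following.

\medskip\noindent
\textbf{Lemma 3.} \emph{With $\epsilon=\delta/400$, a single pulse gives an $(\epsilon^3,\,T'/2,\,0.37\delta)$ link.}

\medskip
With this $\epsilon$, one amplification by Bob and one by Alice give
\begin{equation}
(\epsilon^3,T'/2,0.37\delta)\to(\epsilon^9,\epsilon,0.37\delta-15\epsilon)\to(\epsilon,\epsilon^5,0.37\delta-30\epsilon).
\end{equation}
They consume at most $3/T'$ and $2\epsilon^{-9}$ copies, respectively. The result yields a standard link with gap $\delta/4$. From here on, no cost depends on $T$.

After $J\le1+\log_{3/2}(4/\delta)$ cycles (\ref{cycle}), the gap is at least $1$, and we have a $(10^{-12},10^{-12},1)$ link. The product of $14$ such links is a $(t,t,14)$ link, with the absolute constant $t=10^{-168}$. Since $T'\ge\delta\min(T,1)/200$, its cost is
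\begin{equation}
m_0\le14\cdot\frac{3}{T'}\cdot2\Big(\frac{400}{\delta}\Big)^{9}\Big[8\Big(\frac{400}{\delta}\Big)^{23}\Big]^J\le\frac{\exp[C_0\ln^2(2/\delta)]}{\min(T,1)}
\label{cost}
\end{equation}
pulses, for an absolute constant $C_0$. The alternation of two complementary steps is modeled on the two-way processing of Gottesman and Lo \cite{GL03}, although the steps are different.

\medskip
\textit{CV QKD with iterated amplification}.---A $(t,t,14)$ link is good enough for Maurer's advantage distillation \cite{Maurer93}. For each copy, Alice and Bob draw a public uniform $\omega\in\{\pm1,\pm i\}$. They then draw private bits $X,Y\in\{\pm1\}$ with means $\mathrm{Re}(\omega\phi)/2$ and $\mathrm{Re}(\bar\omega\psi)/2$. A \emph{round} consists of $L$ copies, where
\begin{equation}
L=\lceil3/\varrho\rceil,\qquad \varrho=te^7/8 .
\end{equation}
Alice announces the products $X_1X_j$. Bob accepts the round if $Y_1Y_j=X_1X_j$ for all $j$, and the raw key bits are then $X_1$ and $Y_1$.

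Let $\sigma_{p,\pm}$ be Eve's unnormalized state when the complete transcript of the round is $p$ and $X_1=\pm1$. Let $\Fid(\sigma,\sigma')=\|\sqrt\sigma\sqrt{\sigma'}\|_1$ denote the fidelity. In Appendix D we prove:

\medskip\noindent
\textbf{Lemma 4.} \emph{On $\mathcal{L}$, a round is accepted with probability $P\ge2^{-L}$. The raw bits are then uniform and differ with probability less than $0.0025$. Moreover,}
\begin{equation}
2\sum_{p\ \mathrm{accepted}}\Fid(\sigma_{p,+},\sigma_{p,-})\ge0.95\,P .
\label{fid}
\end{equation}

The last step removes the assumption on the channel. Alice and Bob sacrifice half of the rounds for a test, and then apply error correction and privacy amplification (Appendix E).

\medskip\noindent
\textbf{Lemma 5.} \emph{If the conclusions of Lemma 4 hold on $\mathcal{L}$, then $N$ rounds give at least $0.2PN$ key bits for large $N$. The key is secure against arbitrary attacks with error $e^{-\Omega(N)}$, and the abort probability on $\mathcal{L}$ tends to zero.}

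\medskip
A round uses $Lm_0$ pulses, so $K\ge0.2\cdot2^{-L}/(Lm_0)$. As $L$ is an absolute constant, Eq.~(\ref{cost}) gives Eq.~(\ref{main}). This proves the theorem.

Calibrated detector imperfections do not lower the threshold. After a rescaling of the outcomes, finite efficiency and Gaussian electronic noise are equivalent to pure loss in front of an ideal detector. They reduce $T$ by a constant factor and leave $\delta$ unchanged.

\medskip
\textit{Conclusion}.---A virtual noiseless amplifier can be run without rejection, on arbitrary bounded functions of the data, and repeatedly. As a result, coherent states and Gaussian detection attain both the noise threshold and the loss scaling of the best quantum protocols, including those that use quantum memories. The Gaussian form of the channel enters only through the first link. The same construction gives a positive rate on any memoryless channel for which bounded functions of the data satisfy (\ref{link}) with $d>0$.

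The theorem concerns thresholds and scaling, and is not a practical proposal. Our unoptimized estimates make $C$ and the required block length astronomically large, and the test in Appendix E uses more than the covariance matrix. We have also not determined the optimal dependence on $\delta$. The upper bound of Ref.~\cite{PLOB} behaves as $T\delta^2$ at high loss and small $\delta$, and we leave open whether a rate $T\delta^{O(1)}$ is achievable.

\appendix*
\section{}

\subsection{Clipping of an unbounded outcome}

We prove Lemma 1. Put $R=4/(\epsilon\sqrt u)$, and let Alice output $\phi'=\phi/\max(|\phi|,R)$, so that $|\phi'|\le1$. The remainder $\phi_0=\phi-R\phi'$ obeys
\[
|\phi_0|=\max(|\phi|-R,0)\le\frac{|\phi|^2}{4R},\qquad (\E|\phi_0|^2)^{1/2}\le\frac4R=\epsilon\sqrt u .
\]
Let $F_0$ be its first moment. The Cauchy--Schwarz inequality for the measurement $\Pi_A$ gives
\[
\langle F_0^\dagger F_0\rangle\le\E|\phi_0|^2\le\epsilon^2u,\qquad |\langle F_0G\rangle|\le\big(\E|\phi_0|^2\,\langle G^\dagger G\rangle\big)^{1/2}\le\epsilon\sqrt{uv}.
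\]
The new first moment is $F'=(F-F_0)/R$. Using $d\ge0$, we find
\[
\langle F'^\dagger F'\rangle\le u':=\frac{(1+\epsilon)^2u}{R^2},\qquad |\langle F'G\rangle|^2\ge\Big(\frac{1-\epsilon}{1+\epsilon}\Big)^2e^du'v\ge e^{d-5\epsilon}u'v .
\]
Finally, $u'\ge\epsilon^2u^2/16\ge\epsilon^3u^2$. \hfill$\square$

\subsection{Quantum operation equivalent to the virtual amplifier}

We prove Lemma 2. Rescale so that $r:=\langle FG\rangle=e^{d/2}\sqrt{uv}$. Take $M=\lceil1/v\rceil$ and $\kappa^2=\epsilon/(Mv)\le\epsilon$. For given $\Phi$, the rule (\ref{announce}) amounts to a measurement on copy $j$ with elements
\begin{equation}
\Pi_j(w|\Phi)=\tfrac14\big[1+\kappa\zeta G_j+\kappa\bar\zeta G_j^\dagger\big],\qquad \zeta=\bar we^{-i\Phi}.
\end{equation}
They satisfy
\begin{equation}
\sum_w\Pi_j(w|\Phi)=1,\qquad \sum_w w\,\Pi_j(w|\Phi)=\kappa e^{-i\Phi}G_j .
\label{wmoment}
\end{equation}

We first factorize these elements. This is the degree-one case of the operator Fej\'er--Riesz theorem \cite{Rosenblum68}, which we derive because we need a bound on one factor. Since $\|G\|\le1$, the map $Z\mapsto1-\kappa^2G^\dagger Z^{-1}G$ sends the set $\tfrac12\le Z\le1$ into itself. It is a contraction there, with constant $4\kappa^2<1$, and its fixed point obeys $Z\ge1-2\kappa^2$. Set $S_0=Z^{1/2}$ and $S_1=\kappa Z^{-1/2}G$. Then
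\begin{equation}
S_0^\dagger S_0+S_1^\dagger S_1=1,\qquad S_0^\dagger S_1=\kappa G,\qquad S_1^\dagger S_1\le\frac{\kappa^2G^\dagger G}{1-2\kappa^2}.
\label{factor}
\end{equation}
In particular, $\Pi_j(w|\Phi)=\tfrac14(S_0+\zeta S_1)^\dagger(S_0+\zeta S_1)$ on copy $j$.

Now give Bob a fictitious oscillator with number states $|n\rangle$. For $w=(w_1,\dots,w_M)$, define the Kraus operator
\begin{equation}
W_w=2^{-M}\sum_{I\subseteq\{1,\dots,M\}}\Big(\bigotimes_{j\in I}\bar w_jS_1^{(j)}\bigotimes_{j\notin I}S_0^{(j)}\Big)\otimes\big|\,n=|I|\,\big\rangle .
\end{equation}
The phase of the oscillator is measured with the elements $|\Phi\rangle\langle\Phi|\,d\Phi/2\pi$, where $|\Phi\rangle=\sum_{n\ge0}e^{in\Phi}|n\rangle$. We have $\langle\Phi|W_w=2^{-M}\bigotimes_j(S_0+\bar w_je^{-i\Phi}S_1)$, so
\begin{equation}
W_w^\dagger|\Phi\rangle\langle\Phi|W_w=\bigotimes_j\Pi_j(w_j|\Phi).
\label{equiv}
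\end{equation}
This operation followed by the phase measurement therefore produces the same joint state of $w$, $\Phi$, Alice's outcomes and Eve's system as the classical procedure. The new link has vectors $W_w\bigotimes_j|\Psi_{p_j}\rangle$, with $w$ added to the public record. The first moments of the outcomes (\ref{newout}) are
\[
F'=M^{-1/2}\sum_jw_jF_j,\qquad G'=\sum_{n\ge0}|n\rangle\langle n+1| .
\]

Since $G'^\dagger G'=1-|0\rangle\langle0|$, Eq.~(\ref{factor}) gives
\[
\langle G'^\dagger G'\rangle=1-\langle S_0^\dagger S_0\rangle^M\le M\langle S_1^\dagger S_1\rangle\le v_1:=\frac{\epsilon}{1-2\epsilon}.
\]
The other two averages are evaluated with Eq.~(\ref{equiv}). For fixed $\Phi$ the copies are independent, and Eq.~(\ref{wmoment}) gives $\E(w_j\phi_j|\Phi)=\kappa re^{-i\Phi}$. Hence
\[
\langle F'G'\rangle=\sqrt M\,\kappa r=e^{d/2}\sqrt{\epsilon u}.
\]
In $\langle F'^\dagger F'\rangle$, each of the $M$ diagonal terms is $\langle F^\dagger F\rangle/M$. By Eq.~(\ref{wmoment}), each of the $M(M-1)$ other terms is $\kappa^2r^2/M$. Thus
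\[
\langle F'^\dagger F'\rangle\le u+M\kappa^2r^2=u_1:=u(1+\epsilon e^d).
\]
For $d\le2$ and $\epsilon\le1/100$ we obtain
\[
\frac{|\langle F'G'\rangle|^2}{u_1v_1}=\frac{e^d(1-2\epsilon)}{1+\epsilon e^d}\ge e^{d-10\epsilon}.
\]

It remains to clip $\phi'$. Given $\Phi$, its mean has modulus $e^{d/2}\sqrt{\epsilon u}<1$. Its fluctuation is $M^{-1/2}$ times a sum of $M$ independent centered terms of modulus at most $2$, so the fluctuation has fourth absolute moment at most $3\cdot2^4$. Therefore $(\E|\phi'|^4)^{1/4}\le1+2\cdot3^{1/4}<4$. Lemma 1 now gives an $(\epsilon^3u_1^2,v_1,d-15\epsilon)$ link, and $u_1\ge u$, $v_1\ge\epsilon$. \hfill$\square$

\subsection{Evaluation of the first link}

We prove Lemma 3. To emulate a beam splitter of transmittance $\eta$, Bob replaces $\beta$ by $\sqrt\eta\,\beta+\sqrt{1-\eta}\,\beta_0$, where $\beta_0$ is an independent sample of the vacuum statistics. He treats $x$ in the same way. For every input state, the result is that of an ideal detector behind the beam splitter. We regard this beam splitter as part of the channel, which can only help Eve. It multiplies both $T$ and $\bar n$ by $\eta$. So Eq.~(\ref{moments}) holds with $T'$ in place of $T$, and $T'\le\mu\le\delta/100$.

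Before clipping, Alice's outcome is $\gamma$, with first moment $F=\hat a$. We have $\langle F^\dagger F\rangle=1$ and $\E|\gamma|^4=8$.

Both of Bob's measurements are phase covariant. His first moment therefore has the form $G=\sum_{n\ge0}g_n|n\rangle\langle n+1|$, with $|g_n|\le1$. For heterodyne detection,
\[
g_0=\frac1\pi\int|\beta|e^{-|\beta|^2}d^2\beta=\frac{\sqrt\pi}{2}.
\]
For homodyne detection, $g_0=\langle0|\,\mathrm{sgn}\,\hat x\,|1\rangle=\sqrt{2/\pi}$. In both cases $g_0^2>1/2$.

Bob's state $\rho_B$ is thermal, with populations $q_n=\mu^n/(1+\mu)^{n+1}$. Thus
\[
\langle G^\dagger G\rangle=\sum_n|g_n|^2q_{n+1}\le g_0^2\mu+\mu^2\le v:=g_0^2\mu(1+2\mu).
\]
To find the correlation, note that the joint Husimi function is Gaussian, with $\E(\gamma|\beta)=\sqrt{2T'}\,\bar\beta/(1+\mu)$. An operator is determined by its Husimi function, so
\[
\Tr_A(\hat a\rho_{AB})=\frac{\sqrt{2T'}}{1+\mu}\,\hat b^\dagger\rho_B .
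\]
Using $\sum_{n\ge1}\sqrt{n+1}\,q_n\le\sqrt2\,\mu\le2g_0\mu$, we get
\[
|\langle FG\rangle|=\frac{\sqrt{2T'}}{1+\mu}\Big|\sum_ng_n\sqrt{n+1}\,q_n\Big|\ge\sqrt{2T'}\,g_0(1-4\mu).
\]
It follows that
\[
\frac{|\langle FG\rangle|^2}{v}\ge\frac{2}{2-\delta}\,\frac{(1-4\mu)^2}{1+2\mu}\ge e^{\delta/2-11\mu}\ge e^{0.39\delta}.
\]
Apply Lemma 1 with $u=1$ and $\epsilon=\delta/400$. The remaining gap exceeds $0.37\delta$, and $v\ge T'/2$. \hfill$\square$

\subsection{Evaluation of Eve's information}

We prove Lemma 4. Consider one copy of the $(t,t,14)$ link, rescaled so that $\langle FG\rangle=te^7$. Absorb $\omega$ into the outcomes and into the public record. This leaves (\ref{link}) unchanged, and makes $\E\phi$, $\E\psi$ and $\E(\phi\bar\psi)$ vanish. Hence $X$ and $Y$ are uniform, and $\E(XY)=\langle FG\rangle/8=\varrho$.

The bits result from the measurements $(1\pm\hat f)/2$ and $(1\pm\hat g)/2$, where $\hat f=(F+F^\dagger)/4$ and $\hat g=(G+G^\dagger)/4$ have norm at most $1/2$. When the record is $p$ and $X=Y=\pm1$, Eve's unnormalized state is $(\Sigma_p\pm\Delta_p)/4$, where
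\[
\Sigma_p=\Tr_{AB}\big[(1+\hat f\hat g)|\Psi_p\rangle\langle\Psi_p|\big],\qquad \Delta_p=\Tr_{AB}\big[(\hat f+\hat g)|\Psi_p\rangle\langle\Psi_p|\big].
\]
Put $|\chi_p\rangle=(F+G)|\Psi_p\rangle$, so that $\sum_p\|\chi_p\|^2\le4t$. For any element $Q$ of a measurement by Eve,
\[
s:=\Tr\,Q\Sigma_p\ge\tfrac34\langle\Psi_p|Q|\Psi_p\rangle,\qquad s':=\Tr\,Q\Delta_p=\tfrac12\mathrm{Re}\langle\Psi_p|Q|\chi_p\rangle .
\]
By Cauchy--Schwarz, $s'^2\le s\langle\chi_p|Q|\chi_p\rangle/3$. Since $|s'|\le s$, this implies
\[
\sqrt{(s+s')(s-s')}\ge s-\tfrac13\langle\chi_p|Q|\chi_p\rangle .
\]
The fidelity is the infimum, over measurements, of the classical fidelity of the outcome distributions \cite{FuchsCaves}. Summing over the outcomes and over $p$ gives
\[
\sum_p\Fid(\Sigma_p+\Delta_p,\Sigma_p-\Delta_p)\ge1+\varrho-\tfrac43t .
\]
Eve's two normalized states for $X=Y=\pm1$, including the record, therefore have fidelity $\Fid_1\ge1-4t/3$.

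The rest is the standard analysis of the repetition code \cite{Maurer93,BaeAcin07}. The acceptance probability and the error rate are
\[
P=\Big(\frac{1+\varrho}2\Big)^L+\Big(\frac{1-\varrho}2\Big)^L\ge2^{-L},\qquad e_b=\frac1P\Big(\frac{1-\varrho}2\Big)^L\le e^{-2\varrho L}\le e^{-6}<0.0025 .
\]
There are $2^{L-1}$ possible values of Alice's announcement. For each, keep in $\sigma_{p,\pm}$ only the part with $X_j=Y_j$ for all $j$. The fidelity is monotone in the operator order, so this cannot increase it. The two parts have weight $[(1+\varrho)/4]^L$ each, and they are product states with opposite bits in every factor. Thus
\[
2\sum_p\Fid(\sigma_{p,+},\sigma_{p,-})\ge\Big(\frac{1+\varrho}2\Big)^L\Fid_1^L=P(1-e_b)\,\Fid_1^L .
\]
Since $L\le4/\varrho$, we have $\Fid_1^L\ge1-\tfrac{128}{3}e^{-7}>0.96$. Equation (\ref{fid}) follows. \hfill$\square$

\subsection{Security against general attacks}

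We prove Lemma 5 by the phase-error method \cite{Koashi09} with a twisted key qubit \cite{HHHO05}. The phase errors are bounded by an operator inequality and Azuma's inequality, as in Ref.~\cite{Matsuura21}. In this subsection $A$ and $B$ denote all the optical modes of one round in the entanglement-based picture. The symbol $\langle\cdot\rangle_{\mathcal L}$ denotes an average in the state produced by $\mathcal{L}$.

\emph{Phase-error operator.} A round has finitely many possible transcripts. For an accepted transcript $p$, let $\Lambda_{p,\pm}$ be the measurement operator on $AB$ for the event that $p$ occurs and $X_1=\pm1$. By Uhlmann's theorem \cite{Uhlmann76}, there is a contraction $U_p$ on $AB$ with
\[
\big\langle\Lambda_{p,+}^{1/2}U_p\Lambda_{p,-}^{1/2}\big\rangle_{\mathcal L}=\Fid(\sigma_{p,+},\sigma_{p,-}).
\]
Define the isometries $J_{p,+}=\binom10$ and $J_{p,-}=\binom{U_p}{(1-U_p^\dagger U_p)^{1/2}}$ from $AB$ into two copies of $AB$. Replace the round by an instrument with outcome $p$, whose Kraus operators for accepted transcripts are
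\[
V_p=|0\rangle\otimes J_{p,+}\Lambda_{p,+}^{1/2}+|1\rangle\otimes J_{p,-}\Lambda_{p,-}^{1/2}.
\]
For a rejected transcript, use the square root of its measurement operator.

For \emph{every} input state, measuring the new qubit in the basis $|0\rangle,|1\rangle$ reproduces the joint state of $X_1$, $p$ and Eve's system. If the qubit is measured in the conjugate basis instead, call the outcome $(|0\rangle-|1\rangle)/\sqrt2$ a phase error. The event of acceptance with a phase error has the operator
\[
E_{\rm ph}=\frac12\sum_p\Big[\Lambda_{p,+}+\Lambda_{p,-}-\big(\Lambda_{p,+}^{1/2}U_p\Lambda_{p,-}^{1/2}+\mathrm{h.c.}\big)\Big].
\]
It satisfies $0\le E_{\rm ph}\le1$, and Eq.~(\ref{fid}) gives $\langle E_{\rm ph}\rangle_{\mathcal L}\le0.025P$.

\emph{Test function.} For a bounded function $h$ of the raw data of a round, let $\hat h$ be the operator whose average equals $\E h$ in every state. We construct a bounded real $h$ with
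\begin{equation}
\hat h\ge E_{\rm ph},\qquad \langle\hat h\rangle_{\mathcal L}\le0.03P .
\label{witness}
\end{equation}
Put $\tau=0.001P$. Choose a projector $\Pi$ of finite rank such that $Q=(1-E_{\rm ph})^{1/2}\,\Pi\,(1-E_{\rm ph})^{1/2}$ obeys $\langle Q\rangle_{\mathcal L}\ge1-\langle E_{\rm ph}\rangle_{\mathcal L}-\tau$. Note that $Q\le1-E_{\rm ph}$.

Expansion in displacement operators $D(\zeta)$ identifies Hilbert--Schmidt operators with square-integrable functions \cite{CahillGlauber}. Hence $Q$ lies within $\tau$, in operator norm, of an integral $\int k(\zeta)D(\zeta)\,d\zeta$ over the modes of the round, with $k$ continuous and compactly supported.

Such an integral has a bounded unbiased estimator, built mode by mode. On a heterodyned mode with outcome $\beta$, replace $D(\zeta)$ by $\exp(|\zeta|^2/2+\zeta\bar\beta-\bar\zeta\beta)$. On a homodyned mode, write $\zeta=iye^{i\theta}/\sqrt2$ with $y\ge0$, so that $D(\zeta)=e^{iy\hat x_\theta}$. The average over Bob's uniform $\theta$ performs the angular integral, and the estimator is $\pi\int_0^\infty k(iye^{i\theta}/\sqrt2)\,e^{iyx}\,y\,dy$.

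The real part $h_0$ of the resulting estimator satisfies $\|\hat h_0-Q\|\le\tau$. Then $h=1+\tau-h_0$ obeys $\hat h\ge1-Q\ge E_{\rm ph}$ and $\langle\hat h\rangle_{\mathcal L}\le\langle E_{\rm ph}\rangle_{\mathcal L}+3\tau$. This proves (\ref{witness}).

\emph{Protocol.} After all measurements, each of the $N$ rounds is publicly and independently declared a test round or a key round, with probability $1/2$ each. The data of the test rounds are published. Alice and Bob abort unless $\sum_{\rm test}h\le0.016PN$ and at least $N_1=\lceil0.45PN\rceil$ key rounds are accepted. They keep the first $N_1$ raw bits.

Alice sends a syndrome of $\lceil0.03N_1\rceil$ bits and a two-universal hash of $\lceil0.02N_1\rceil$ bits. Bob decodes and announces whether the hash matches. If it does, both compress their strings to $\lfloor N_1/2\rfloor$ bits by two-universal hashing, and otherwise they abort. For large $N$ the key length exceeds $0.2PN$.

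On $\mathcal{L}$, the test sum has mean at most $0.015PN$, and the number of accepted key rounds has mean $0.5PN$. The binary entropy of the error rate is below $h_2(0.0025)<0.026$, so a suitable syndrome code decodes with probability tending to one. The abort probability therefore tends to zero. Under any attack, the probability of ending with different keys is at most $2^{-0.02N_1}$.

\emph{Secrecy.} Let the state of all $N$ rounds and Eve be arbitrary. Suppose that the rounds are processed one after another, and that the qubits are measured in the conjugate basis. Let $D_j$ be the value of $h$ if round $j$ is a test round. In a key round, let $D_j=-1$ if there is a phase error and $D_j=0$ otherwise.

If $\rho_j$ is the state of round $j$ conditioned on all earlier results, then (\ref{witness}) gives
\[
\E(D_j\,|\,\text{past})=\tfrac12\Tr\,\rho_j(\hat h-E_{\rm ph})\ge0 .
\]
Also $|D_j|\le H:=\max(1,\sup|h|)$. By Azuma's inequality,
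\[
\Pr\Big(\sum_jD_j\le-0.002PN\Big)\le\eta_N:=\exp\big(-2\times10^{-6}P^2N/H^2\big).
\]
So the probability of passing the test with more than $0.018PN\le0.04N_1$ phase errors is at most $\eta_N$.

Return to the state before the $N_1$ kept qubits are measured. For each value of the public data that passes both checks, purify the state. Project the qubits onto the set $\Omega$ of conjugate-basis strings with at most $0.04N_1$ errors. In total, this removes weight at most $\eta_N$. What remains has the form $|\Theta\rangle=\sum_{e\in\Omega}|e\rangle|\Theta_e\rangle$. For every key string $z$, Cauchy--Schwarz gives, as in Ref.~\cite{BoumanFehr},
\[
\langle z|\Theta\rangle\langle\Theta|z\rangle\le2^{-N_1}|\Omega|\sum_{e\in\Omega}|\Theta_e\rangle\langle\Theta_e| .
\]
The right-hand side does not depend on $z$, and $|\Omega|\le2^{N_1h_2(0.04)}$. Hence, with smoothing parameter $O(\sqrt{\eta_N})$, the min-entropy of Alice's string given Eve and the public data is at least $N_1[1-h_2(0.04)]>0.75N_1$.

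The syndrome, the hash and Bob's reply lower this by at most $0.05N_1+3$ bits. By the leftover hash lemma, valid also for infinite-dimensional side information \cite{TSSR11,BFS16}, hashing a string of $\varepsilon$-smooth min-entropy $k$ to $\ell$ bits leaves a secrecy error $O(\varepsilon+2^{-(k-\ell)/2})$. Here this is $O(\sqrt{\eta_N}+2^{-0.1N_1})=e^{-\Omega(N)}$. \hfill$\square$

\end{document}
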